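# Minimum Arborescences Without Sorting

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that finds a minimum-cost spanning arborescence of a directed graph with $n$ vertices, $m$ arcs, and real costs in $O\big(m\sqrt{\log n}\,(\log\log n\cdot\log\log\log n)^{1/4}\big)$ time. To our knowledge, this is the first improvement for sparse graphs on the $O(m+n\log n)$ bound of Gabow, Galil, Spencer, and Tarjan from 1986. The algorithm uses two ideas also found in hollow heaps: obsolete nodes stay in place, and a node acquires extra parents where an ordinary heap would be restructured. These ideas turn the heaps of Edmonds' algorithm into a graph of bounded out-degree. A long run of delete-min and meld operations becomes one search of this graph, and the search need not sort what it finds.

## 1 Introduction

An *arborescence* of a directed graph with root $r$ is a set of arcs that contains no arc into $r$, exactly one arc into every other vertex, and a path from $r$ to every vertex. The *minimum arborescence problem*, or directed minimum spanning tree problem, asks for an arborescence of least total cost. Costs are real numbers, which an algorithm may add, subtract, and compare. All other values are integers of $O(\log n)$ bits.

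Chu and Liu [6], Edmonds [10], and Bock [2] solved the problem by repeatedly contracting cycles of cheapest entering arcs. Tarjan [18] implemented this method in $O(m\log n)$ time; see also [3]. Gabow, Galil, Spencer, and Tarjan [13] used Fibonacci heaps [12] to obtain $O(m+n\log n)$. Faster algorithms exist for integer costs on a word RAM [16], but we know of none for real costs. In contrast, undirected minimum spanning trees can be found in almost-linear time [4], and in linear expected time [15].

The $n\log n$ term is unavoidable if cycles are contracted one at a time. Take vertices $r,x,y_1,\dots,y_p$, arcs $(x,y_i)$ of cost zero, arcs $(y_i,x)$ of cost $a_i>0$, and a very expensive arc $(r,x)$. Edmonds' algorithm contracts the $y_i$ in increasing order of $a_i$, so it sorts.

Dijkstra's shortest path algorithm [7] has the same bottleneck. Duan, Mao, Mao, Shu, and Yin [8] removed it, solving the single-source problem in $O(m\log^{2/3}n)$ time. Duan, Mao, Shu, and Yin [9] improved this to $O(m\sqrt{\log n}+\sqrt{mn\log n\log\log n})$. We remove the bottleneck for arborescences. Let $\lg$ denote the base-2 logarithm, and let
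$$\tau=\sqrt{\lg n}\,(\lg\lg n\cdot\lg\lg\lg n)^{1/4}.$$

**Theorem 1.1.** *A minimum arborescence can be found deterministically in $O(m\tau)$ time.*

This improves on [13] whenever $m=o(n\log n/\tau)$. Throughout, we assume that $n$ is large, that every vertex is reachable from $r$, and that there are no loops, parallel arcs, or arcs into $r$. Thus $n-1\le m<n^2$.

The growth of one contracted vertex in Edmonds' algorithm resembles a backward run of Dijkstra's algorithm, as is well known. But there are many such runs. Each changes the costs, and a later run inherits the unused arcs of earlier ones, so a shortest path algorithm cannot simply be called on each. Meldable heaps handle the inheritance, but they release arcs in sorted order.

Our way out resembles the *hollow heap* of Hansen, Kaplan, Tarjan, and Zwick [14]. In that structure an obsolete node keeps its key and its children, and is destroyed only when it reaches the top. A node may also be given a second parent, so that nothing has to move. We do the same with heaps of arcs. When a growing vertex reaches another one, we do not meld their heaps. We regard the root of the second heap as having one more parent. The heaps then form a graph, whose top part we identify without sorting and destroy all at once.

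Several ingredients are borrowed:

- Cheriton and Tarjan [5] used lazy deletion, multiway melding, and a smallest-first rule for undirected spanning trees.
- Eppstein [11] searched a graph made of heaps to find $k$ shortest paths.
- Our search follows [8] in its interruptible recursion and block queues. It follows [9] in grouping vertices by local searches and charging to arcs whose ends become separated.

We need a search that can be stopped early on an implicitly given graph, so we develop that form and prove it in full.

The paper has five further sections. Section 2 shows how to contract many cycles at once. Section 3 represents the arcs by heaps with hollow nodes and reduces each contraction to one search. Section 4 develops the search. Section 5 supplies the remaining implementation details and proves Theorem 1.1. Section 6 discusses variants and limits.

## 2 Contraction in bulk

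We begin with a contraction rule that uses distances but not their order.

Let $H$ be a directed graph, possibly with parallel arcs, with root $r$ and non-negative costs $c$. Let $K$ be a set of vertices with $r\notin K$, let $x_0\in K$, and let $D\ge0$. Let $d$ be a function on the vertices with $d(x_0)=0$, with $d\le D$ on $K$, and with $d=D$ outside $K$. We call $K$ *contractible* if the following conditions hold.

(a) Each $y\in K\setminus\{x_0\}$ has an entering *parent arc* of cost zero, and these arcs form an arborescence of $K$ with root $x_0$.

(b) Each $y\in K\setminus\{x_0\}$ has an *exit arc* $(y,y')$ with $y'\in K$ and $d(y)=c(y,y')+d(y')$. Following exit arcs from any vertex of $K$ leads to $x_0$.

(c) Every arc $(x,y)$ with $y\in K$ satisfies $d(x)\le c(x,y)+d(y)$.

Form $H'$ by contracting $K$ to one vertex and dropping the arcs inside it. Give each arc $(x,y)$ entering $K$ the cost $c'(x,y)=c(x,y)+d(y)-D$, and leave other costs unchanged.

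To *expand* an arborescence of $H'$ that enters $K$ by the arc $(u,v)$, add the exit arcs on the path from $v$ to $x_0$. Then add the parent arc of each vertex of $K$ that is not on this path.

**Lemma 2.1.** *If $K$ is contractible, the costs $c'$ are non-negative, and expanding a minimum arborescence of $H'$ gives a minimum arborescence of $H$.*

**Proof:** Non-negativity follows from (c).

An expansion gives each vertex of $K$ one entering arc. Following parent arcs backward from any vertex of $K$ meets the path from $v$ to $x_0$, so all of $K$ is reachable. The added arcs cost $d(v)$. Hence expanding an arborescence $F'$ gives an arborescence of cost $c'(F')+D$.

Conversely, let $F$ be an arborescence of $H$. Let $(u,v)$ be the first arc that enters $K$ on the path in $F$ from $r$ to $x_0$. Let $F'$ consist of $(u,v)$ and the arcs of $F$ whose heads are outside $K$. The path from $r$ to $u$ avoids $K$, so $F'$ is an arborescence of $H'$.

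Consider an arc $(x,y)$ on the path in $F$ from $v$ to $x_0$. If $y\in K$, then $d(x)-d(y)\le c(x,y)$. If $y\notin K$, then $d(x)-d(y)\le0$. Summing shows that the arcs of this path with heads in $K$ cost at least $d(v)$ in total. Therefore
$$c(F)-c'(F')\ \ge\ c(u,v)+d(v)-c'(u,v)\ =\ D.\qquad\Box$$

Our algorithm maintains a partition of the vertices into *clusters*, which are the vertices of the contracted graph. We call the costs in this graph *reduced costs*. Initially every vertex is a cluster, and the reduced cost of an arc is its cost minus the least cost of an arc with the same head. This shift changes the cost of all arborescences equally.

Some clusters have a parent arc. We maintain the following *forest invariant*:

> Reduced costs are non-negative. Parent arcs have reduced cost zero and form a forest on the clusters. The cluster $\{r\}$ is a root of this forest.

Initially there are no parent arcs. The *weight* of a tree of the forest is the number of input arcs whose heads lie in it. A *phase* does the following.

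1. Among the trees not containing $r$, choose a tree $T$ whose weight $w$ minimizes $\lfloor\lg w\rfloor$. Let $C_0$ be its root.
2. Find a contractible set $K$ of clusters of $T$, with $x_0=C_0$ and with the existing parent arcs. Also find an arc from outside $T$ into $K$ whose reduced cost after contraction is zero.
3. Contract $K$, and make this arc the parent arc of the new cluster.

When one tree remains, take its parent arcs and expand the contractions in reverse order.

**Theorem 2.2.** *The algorithm maintains the forest invariant and returns a minimum arborescence after $n-1$ phases.*

**Proof:** The set $K$ is a subtree of $T$ containing its root, so contracting $K$ leaves a tree. The remaining parent arcs have heads outside $K$ and keep their reduced costs. Step 3 attaches $T$ to another tree by an arc of reduced cost zero. Thus the invariant is preserved, and the number of trees falls by one.

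The final parent arcs form an arborescence of cost zero in a graph with non-negative costs, which is minimum. Now apply Lemma 2.1 to each contraction. $\Box$

**Lemma 2.3.** *The weights of the trees chosen in all phases sum to $O(m\log n)$.*

**Proof:** A chosen tree of weight $w$ either joins the tree containing $r$, which is never chosen, or joins a tree of weight greater than $w/2$. So each arc is counted $O(\log m)$ times. $\Box$

## 3 Hollow heaps of arcs

It remains to implement step 2. Each cluster has a *leftist heap*, a heap-ordered binary tree. We use two standard facts [5; 19, Section 3.3]. Every subtree of a leftist heap is a leftist heap. Any $p$ leftist heaps with at most $w$ nodes in all can be melded in $O(p+p\log(w/p))$ time.

A root stores its key, and every other node stores the difference between its key and that of its parent. We can thus shift all keys in a heap in constant time. Melding works downward from the roots, so it can recover the keys it needs as it goes.

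Initially each arc has one node, in the heap of its head. A node is *full* while the ends of its arc are in different clusters, and *hollow* afterward. We do nothing when a node becomes hollow. It keeps its key, which remains a lower bound on the keys below it. We maintain the following *heap invariant*:

> The heap of a cluster contains a full node for each arc entering the cluster, whose key is the reduced cost of the arc. Its other nodes are hollow nodes of arcs inside the cluster. All keys are non-negative and in heap order.

In a phase with tree $T$, a *target* is a node in a heap of $T$ whose arc has its tail outside $T$. The *search graph* $\Gamma$ has as vertices the clusters of $T$ and the nodes of their heaps. Its arcs are:

- from each cluster to the root of its heap, with length equal to the key of that root;
- from each cluster other than $C_0$ to its parent cluster, with length zero;
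- from each non-target node to each of its children, with length equal to the difference of their keys;
- from each full non-target node to the cluster containing the tail of its arc, with length zero.

Arcs of the last kind provide the extra parents. Through them a heap hangs below every node that leads to its cluster. We never build $\Gamma$, since the arcs leaving a vertex can be read from the data structure.

The graph $\Gamma$ has non-negative lengths, out-degree at most three, and at most $2w$ vertices. No arc leaves a target. Some target is reachable from $C_0$: follow backward a path from $r$ to $C_0$ in the contracted graph, descending in each heap to the node of the next arc, until a target is met.

Let $\mathrm{dist}$ denote distance from $C_0$ in $\Gamma$. Let $z$ be a nearest target, let $D=\mathrm{dist}(z)$, and let
$$X=\{v:\ v\text{ is not a target and }\mathrm{dist}(v)\le D\}.$$
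Given $X$, its distances, and a shortest path tree on it, we complete the phase as follows.

Let $K$ be the set of clusters in $X$, with $d=\mathrm{dist}$ on $K$. Use the arc of $z$ as the new parent arc. Destroy all nodes in $X$. This breaks the heaps of $K$ into subtrees. Shift the keys of each subtree that came from cluster $Y$ by $d(Y)-D$, and meld the subtrees into the heap of the new cluster.

**Theorem 3.1.** *This method correctly implements a phase and maintains the heap invariant.*

**Proof:** A node has at most one entering arc in $\Gamma$. So a reachable node in the heap of $Y$ has distance $\mathrm{dist}(Y)$ plus its key.

The parent of a cluster in $K$ is in $K$, because of the zero-length arc to it. This gives (a).

For (b), let $Y\in K\setminus\{C_0\}$, and let $Y'$ be the preceding cluster on the shortest path to $Y$. The path goes from $Y'$ to $Y$ either directly, along the parent arc of $Y'$ reversed, or through the node of an arc from $Y$ into $Y'$. Either way we obtain an arc from $Y$ into $Y'$ of reduced cost $d(Y)-d(Y')$. We make it the exit arc of $Y$.

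For (c), consider an arc $e$ of reduced cost $c(e)$ entering $Y\in K$. If $d(Y)+c(e)\ge D$, the condition holds because $d\le D$. Otherwise no node on the heap path to the node of $e$, including that node, is a target, since the first such target would be nearer than $z$. The cluster containing the tail of $e$ therefore has distance at most $d(Y)+c(e)$, and it is in $K$.

The node $z$ is in the heap of some $Y\in K$, and $d(Y)$ plus its key equals $D$. So its arc gets reduced cost zero.

Each full node in $X$ has a zero-length arc to the cluster of its tail, which is therefore in $K$. Thus every destroyed node is hollow after the contraction. The heap ancestors of a node in $X$ are in $X$, so what remains is a set of complete subtrees. The root of each is a target or has distance greater than $D$, so its shifted key is non-negative. For arcs entering $K$, the shift is exactly the change in reduced cost. $\Box$

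**Lemma 3.2.** *The sizes of the sets $X$ sum to at most $m+2n$. Building, dismantling, and melding heaps takes $O(m\log\log n)$ time in all.*

**Proof:** Each node is destroyed at most once. A phase reduces the number of clusters by $|K|-1$, so the sizes of the sets $K$ sum to less than $2n$.

The initial heaps take $O(m)$ time. A phase melds $p\le2|X|$ subtrees with at most $w$ nodes. If $p\ge w/\lg^2m$, this takes $O(p\log\log m)$ time. Otherwise it takes $O(w/\log m)$ time. Sum over the phases, using Lemma 2.3. $\Box$

We can therefore afford $O(\tau)$ time for each vertex of $X$. By Lemma 2.3 we can also afford to overshoot $X$ by $O(w/\log n)$ vertices in each phase. The next section meets this budget.

## 4 Exploration without sorting

In this section we are given a graph with non-negative arc lengths and out-degree at most three. The arcs leaving a vertex can be listed in constant time.

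To break ties we use *labels*. A label is a triple consisting of a length, an arc count, and an arc. Labels are compared lexicographically, with any fixed order on arcs. If $\lambda=(a,h,f)$, let $\lambda\oplus e=(a+\mathrm{length}(e),\,h+1,\,e)$. Then $\lambda\oplus e>\lambda$, and $\lambda\le\lambda'$ implies $\lambda\oplus e\le\lambda'\oplus e$.

The source has an initial label $\kappa$, whose arc is a real or dummy arc into the source. The walk $e_1,\dots,e_j$ from the source has label $\kappa\oplus e_1\oplus\dots\oplus e_j$. Let $\mu(v)$ be the least label of a walk to $v$, or $\infty$ if there is none. If $v$ is reachable and not the source, and the arc of $\mu(v)$ is $e=(u,v)$, then $\mu(v)=\mu(u)\oplus e$. We call $u$ the *predecessor* of $v$.

An *explorer* is given the source, $\kappa$, and a bound $B>\kappa$, possibly infinite. It works in steps and advances a *front* $\beta$ from $\kappa$ toward $B$. After each step it has *finished* exactly the vertices with $\mu(v)<\beta$, and it knows $\mu$ for them. It is *exhausted* when $\beta=B$.

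An explorer has *capacity* $s$, *cost* $g$, and *stride* $\sigma$ if the following hold whenever every step begins with fewer than $s$ vertices finished:

- each step finishes at most $\sigma$ vertices;
- the total time after any step is $O(g)$ per finished vertex.

For $s\ge2$, Dijkstra's algorithm is an explorer of capacity $s$, cost $\lg s$, and stride one.

**Theorem 4.1.** *Let $k\ge2$ and $g\ge1$ be integers, and let $t=kg$. Suppose there is an explorer of capacity $k$, cost $g$, and stride at most $k$. Then for every $s$ there is an explorer of capacity $s$, cost $t+(\lg s)/k$, and stride $\max\{1,s/2^t\}$.*

We call the given explorer the *inner* explorer. If $s<2^{4t}$, Dijkstra's algorithm proves the theorem. Otherwise let
$$L=\lfloor(\lg s)/t\rfloor-3\ge1,\qquad M_i=2^{it},\qquad N_i=kM_{i+1}.$$

### 4.1 Offers, queues, and calls

For each vertex $v$ we keep a value $\delta(v)\ge\mu(v)$. It is the label of some walk to $v$, or $\infty$, and it never increases.

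Pending work is recorded in *offers*. An offer is a label, and its *vertex* is the head of its arc. Initially $\delta=\kappa$ at the source, $\delta=\infty$ elsewhere, and $\kappa$ is the only offer.

To *finish* a set $Z$, first mark all its vertices finished. Then consider each arc $e=(v,u)$ with $v\in Z$ and $u$ unfinished. If $\delta(v)\oplus e\le\delta(u)$, set $\delta(u)=\delta(v)\oplus e$ and create this label as a new offer. Each arc yields at most one offer, so offers are distinct.

As with the nodes of a hollow heap, we never change an offer or search for it. An offer is *hollow* if its vertex $v$ is finished or $\delta(v)$ is less than the offer. Otherwise it equals $\delta(v)$. Hollow offers are discarded when we come upon them.

A *chunk* is a non-empty set of at most $k$ offers, and its *key* is its least offer. A *queue* at level $i\ge1$ covers a range $[\beta,B)$ of labels. It consists of *blocks* whose half-open ranges partition this range. A block is an unsorted list of at most $M_i$ chunks whose keys are in its range. The blocks are kept in a balanced search tree. A queue supports three operations.

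- *Insert* a chunk. Add it to the proper block. If the block now has $M_i+1$ chunks, split it at the median key.
- *Remove* the first block.
- *Prepend* a level-$(i-1)$ queue whose range ends where this one begins. Scan its blocks in order, concatenating them until at least $M_i/2$ chunks have accumulated. Make these a new block, and repeat. Only the last new block can have fewer than $M_i/2$ chunks.

A *call* has a level $i<L$, a range $[A,B)$, and a *batch* $S$. The batch consists of at most $N_i$ offers in the range, none of which is hollow when the call begins. The call has a front $\beta$, initially $A$, a queue $Q$, and a list $R$. To *place* an offer is to insert it into $Q$ as a one-offer chunk, or *single*, if it is less than $B$, and to append it to $R$ otherwise.

The call returns $\beta$, $Q$, and $R$. It is *complete* if it returns $\beta=B$, and *partial* otherwise. A call with an empty batch returns $\beta=B$ at once.

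**A call at level zero** runs Dijkstra's algorithm. Here $Q$ is an ordinary balanced search tree, initially holding $S$. Repeat the following until $Q$ is empty or the call has finished $tN_0$ vertices: remove the least offer, and unless it is hollow, finish its vertex and place the new offers.

Before each removal, and on returning, $\beta$ is the least offer in $Q$, or $B$ if there is none. On returning, regard each offer in $Q$ as a block whose range extends to the next offer, or to $B$.

**A call at level $i\ge1$** has three stages.

*Probing.* We build an undirected *probe forest*, initially empty. Process the offers $o\in S$ in turn. If the vertex of $o$ is already in the forest, call $o$ *heavy*.

Otherwise *probe* $o$. Run the inner explorer from the vertex of $o$, with initial label $o$ and bound $B$. For this run, delete all vertices with $\delta<A$ and all arcs leaving forest vertices. The inner explorer has its own labels and marks. We say that it *reaches* the vertices it finishes, and write $\lambda_o(v)$ for their labels. Stop it as soon as a step ends with a forest vertex reached, with at least $k$ vertices reached, or with the explorer exhausted. It reaches at most $2k$ vertices.

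- If a forest vertex or at least $k$ vertices were reached, $o$ is *heavy*. Add the reached non-forest vertices to the forest, joined by their predecessor arcs in the probe. If forest vertices were reached, also add the predecessor arc of one of them.
- Otherwise $o$ is *light*. Set it aside together with its labels $\lambda_o$. For each reached $v$, set $\delta(v)=\min\{\delta(v),\lambda_o(v)\}$.

Every tree of the forest has at least $k$ vertices. Traverse the trees depth-first, one after another, and list the heavy offers in the order in which their vertices are first visited. Cut the list into chunks of $k$ offers, the last possibly smaller. We call these chunks *groups*. Let $Q$ be one empty block with range $[A,B)$, and insert the groups.

*Rounds.* While $\beta<B$ and the call has finished fewer than $tN_i$ vertices, counting those finished by subcalls, do a *round*:

1. Remove the first block of $Q$. Let its range be $[\beta,B')$.
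2. *Open* each chunk in the block: take out its offers less than $B'$, and insert the remainder, if any, back into $Q$. Discard the hollow offers among those taken out. The others form a batch $S'$, of size at most $kM_i=N_{i-1}$.
3. Make a call at level $i-1$ with range $[\beta,B')$ and batch $S'$. Set $\beta$ to the front it returns. If the subcall is partial, prepend its queue to $Q$. Place the offers in its list.

*Closing.* Let $Z$ be the set of unfinished vertices $v$ such that $\delta(v)<\beta$ and $\delta(v)=\lambda_o(v)$ for some light offer $o$ of this call. Finish $Z$ and place the new offers. Discard the light offers less than $\beta$, and place the others.

**The explorer** is a special call at level $L$ with range $[\kappa,B)$. Its queue initially holds the single $\kappa$. It does no probing or closing and has no limit on the number of vertices finished. Each of its steps is one round.

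### 4.2 Correctness

We use one property of the probe of a light offer $o$ in a call with range $[A,B)$. This probe exhausted the inner explorer without reaching the forest. Hence:

> $(*)$ If the probe reached $v$, and $e=(v,u)$ satisfies $\lambda_o(v)\oplus e<B$, and $\delta(u)\ge A$ at the time of the probe, then the probe reached $u$, and $\lambda_o(u)\le\lambda_o(v)\oplus e$.

We maintain three invariants, where $\beta$ is the front of the innermost running call. They hold at the start and end of each call, and between its stages, rounds, and level-zero removals.

1. Every finished vertex $v$ has $\delta(v)=\mu(v)$.
2. If $v$ is unfinished and is the source or has a finished predecessor, then the offer $\mu(v)$ exists.
3. Every existing offer is at least $\beta$, unless it is currently set aside as light.

**Lemma 4.2.** *Suppose the invariants hold and $\mu(v)<\beta$. Then $\delta(v)=\mu(v)$. If no offer is set aside as light, then $v$ is finished.*

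**Proof:** If $v$ is finished, use Invariant 1. Otherwise follow predecessors back from $v$ to the first vertex $a$ that is the source or has a finished predecessor. This vertex is unfinished, so the offer $o=\mu(a)$ exists. Since $o\le\mu(v)<\beta$, it is set aside as light by some running call.

The range $[A,B)$ of that call satisfies $A\le o$ and $\beta\le B$. Every vertex $u$ on the predecessor path from $a$ to $v$ thus has $A\le\mu(u)<B$. Induction along the path, using $(*)$, gives $\lambda_o(u)=\mu(u)$. So the probe of $o$ set $\delta(v)$ to $\mu(v)$. $\Box$

For a call $c$ whose range starts at $A$ and which returns the front $\beta$, define
$$V_c=\{v:\ A\le\mu(v)<\beta\}.$$

**Lemma 4.3.** *The invariants are maintained, and every vertex finished during a call $c$ is in $V_c$.*

**Proof:** We use induction on time.

*Invariant 1.* Suppose a level-zero call removes a non-hollow offer with vertex $v$. Then $\delta(v)=\beta$. By Lemma 4.2, $\mu(v)<\beta$ is impossible, so $\delta(v)=\mu(v)$. A vertex finished in closing has $\delta(v)<\beta$, so Lemma 4.2 again gives $\delta(v)=\mu(v)$. In both cases the label is at least $A$ and is less than the front eventually returned. This also proves the claim about $V_c$.

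*Invariant 2.* If $v$ is unfinished when its predecessor is finished, the offer $\mu(v)$ is created, since $\mu(v)\le\delta(v)$. It is not hollow while $v$ is unfinished. If a level-zero call removes it, $v$ is finished. If it is discarded as a light offer $o<\beta$, then $\lambda_o(v)=\mu(v)=\delta(v)$, so that closing finishes $v$.

*Invariant 3.* When a subcall begins, all non-light offers outside its batch are at least the upper end of its range. They are not touched during the subcall. It therefore suffices to consider the offers a call holds itself. Those created at level zero exceed the offer just removed. Those returned by a subcall are at least its front, which becomes the front of the caller. The light offers kept in closing are at least $\beta$.

It remains to check the offers created in closing. Suppose $v\in Z$, with $\delta(v)=\lambda_o(v)$, creates the offer $o'=\delta(v)\oplus e<\beta$ for a vertex $u$. Then $\delta(u)\ge o'\ge A$ until that moment, so $(*)$ gives $\lambda_o(u)\le o'$. The probe made $\delta(u)\le\lambda_o(u)$. Hence $\delta(u)=\lambda_o(u)=o'<\beta$ when $Z$ was chosen. Thus $u$ was in $Z$ or already finished, and no offer is created for it, a contradiction. $\Box$

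Every call terminates. A round that finishes no vertex creates no offer, and it either discards an offer or removes an empty block. Between steps of the explorer no offer is set aside as light. Lemmas 4.2 and 4.3 then show that the finished vertices are exactly those with $\mu(v)<\beta$, as required.

### 4.3 Efficiency

**Lemma 4.4.** *Let $c$ be a call at level $i<L$ with batch $S$.*

(a) *It finishes at most $4tN_i$ vertices.*

(b) *If it is partial, then $|V_c|\ge tN_i$.*

(c) *If it is complete, then $V_c$ contains the vertices of the offers in $S$ and all vertices of the probe forest.*

(d) *$|S|\le|V_c|$, and the call returns at most $4|V_c|$ offers.*

**Proof:** Part (a) is immediate for $i=0$. For $i\ge1$, fewer than $tN_i$ vertices are finished before the last round. By induction that round finishes at most $4tN_{i-1}\le2tN_i$. Closing finishes at most $kN_i\le tN_i$.

A partial call has finished at least $tN_i$ vertices, so Lemma 4.3 gives (b).

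Each vertex $v$ in (c) has a walk with label less than $B$, so $\mu(v)<B$. It also had $\delta(v)\ge A$ when the call began, so $\mu(v)\ge A$ by Lemma 4.2.

The offers of a batch are distinct and not hollow, so their vertices are distinct. Thus (b) and (c) give $|S|\le|V_c|$. The call creates at most $3|V_c|$ further offers. $\Box$

**Lemma 4.5.** *In a queue at level $i\ge1$, an insertion takes $O(t)$ amortized time, prepending a queue of $p$ chunks takes $O(p+t)$, and removing the first block takes $O(1)$.*

**Proof:** For $i<L$, the queue holds at most $N_i+12tN_i$ chunks, by Lemma 4.4(a). For $i=L$, it holds $O(s)$ chunks. In both cases this is $2^{O(t)}M_i$, and the same bound holds for the number of vertices finished by the call.

Apart from the initial block, a block with fewer than $M_i/2$ chunks arises only from a prepend, at most once per prepend. Each prepend follows a partial subcall, which finished at least $M_i$ vertices. So there are $2^{O(t)}$ blocks, and a search tree operation takes $O(t)$ time.

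A split takes $O(M_i+t)=O(M_i)$ time by linear-time selection [1]. Give a block one credit for each chunk beyond $M_i/2$. A split then frees $M_i/2$ credits. A prepend creates at most $1+2p/M_i$ blocks and needs at most $p$ credits.

A block created by a split or prepend pays at that time for its later removal, whether by a round or by a prepend in the caller. The initial block, unless it is split, is removed from a one-node tree. The blocks returned from level zero take $O(p)$ time to scan. $\Box$

**Proof of Theorem 4.1:** By Lemma 4.4(a), a step finishes at most
$$4tN_{L-1}=4tk\,2^{Lt}\le 4t^2s/2^{3t}\le s/2^t$$
vertices. This bounds the stride.

Fix the end of a step, and let $W$ be the set of finished vertices. The sets $V_c$ of the calls at one level are disjoint subsets of $W$. If $c$ makes subcalls, their sets partition $V_c$. We say that $c$ *separates* an arc if the ends of the arc lie in the sets of two different subcalls of $c$. An arc is separated by at most one call.

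We charge $O(t)$ to an offer when it is first inserted into a queue and when it is discarded. We charge $O(t)$ to an arc when it is separated. At most $3|W|+1$ offers are created and at most $3|W|$ arcs leave $W$, so these charges total $O(t|W|)$.

A level-zero call handles at most $4|V_c|$ offers in a tree of size $2^{O(t)}$. All such calls therefore take $O(t|W|)$ time. We show that a call $c$ at level $i\ge1$ takes $O(g|V_c|)$ time, apart from the charges and the time in its subcalls. For the call at level $L$ we take $V_c=W$.

*Probing and closing in a partial call.* Each offer of the batch accounts for $O(kg)=O(t)$ time. The total is $O(tN_i)=O(|V_c|)$, by Lemma 4.4(b). We also prepay $O(t)$ per offer for opening the groups made by this call. Each opening costs $O(k+t)=O(t)$ and takes out at least one offer. So this pays for all openings of these groups, including those done after the groups have been returned to callers.

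*Probing and closing in a complete call.* A light offer accounts for $O(t)$ time and is discarded in closing, so it is charged.

The probe of a heavy offer reaches at most three forest vertices for each vertex it adds to the forest. By Lemma 4.4(c), these probes take $O(g|V_c|)$ time. If there is any group, then $|V_c|\ge k$, so there are at most $2|V_c|/k$ groups. Inserting them takes $O(t|V_c|/k)=O(g|V_c|)$ time.

*Returned offers and singles.* A subcall $c'$ returns at most $4|V_{c'}|$ offers. If it is partial, then $t\le|V_{c'}|$, so its prepend takes $O(|V_{c'}|)$ time. The offers in its list have never been in a queue. Each is either passed on in constant time or inserted and charged. Opening a single takes constant time, which is paid by the insertion or prepend that put it in $Q$.

*Groups made by a complete call $c$.* These groups are opened only by $c$, at a cost of $O(t)$ each time. There are three kinds of opening.

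1. All offers taken out are hollow. We charge one of them, as it is discarded.
2. The opening contributes an offer to the batch of a partial subcall $c'$. At most $N_{i-1}\le|V_{c'}|/t$ openings do so for a given $c'$. These openings take $O(|V_c|)$ time in all.
3. The opening contributes an offer to the batch of a complete subcall $c'$. By Lemma 4.4(c), the vertex of this offer is in $V_{c'}$.

To count the third kind, color each vertex of the probe forest by the subcall whose set contains it. A group has at most one opening of this kind per color among its vertices. So the number of these openings is at most the number of groups plus the number of color changes along the list of heavy offers.

There are at most $|V_c|/k$ trees, and hence at most that many changes between different trees. For a change within a tree, the depth-first traversal between the two vertices crosses an arc that $c$ separates. The traversal crosses each forest arc only twice. Thus the number of openings is at most $3|V_c|/k$ plus twice the number of arcs separated by $c$. The first term costs $O(g|V_c|)$, and the second is charged.

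Summing over the levels gives time $O((t+gL)|W|)$. Finally, $gL\le(\lg s)/k$. $\Box$

**Corollary 4.6.** *For every $s\le2n^2$ there is an explorer of capacity $s$, cost $\tau$, and stride $\max\{1,s/\lg n\}$.*

**Proof:** Let $g=\lceil\sqrt{\lg\lg n\cdot\lg\lg\lg n}\,\rceil$ and $k=\lceil\sqrt{(\lg n)/g}\,\rceil$. We apply Theorem 4.1 twice.

First use Dijkstra's algorithm as the inner explorer, with capacity $k'=\lceil\sqrt{\lg k/\lg\lg k}\,\rceil$ and cost $\lceil\lg k'\rceil$. This gives an explorer of capacity $k$, stride at most $k$, and cost $O(\sqrt{\lg k\lg\lg k})=O(g)$.

Now use this as the inner explorer. The resulting cost is $kg+(\lg s)/k=O(\sqrt{g\lg n})=O(\tau)$. For large $n$ we have $2^{kg}\ge\lg n$, which gives the stride. $\Box$

## 5 Implementation of the arborescence algorithm

**Finding $X$.** In a phase with weight $w$, run the explorer of Corollary 4.6 on $\Gamma$ from $C_0$. Use capacity $2w$, an initial label of length zero, and bound $\infty$. Stop after the first step that finishes a target. Let $z$ be the finished target of least label. It is a nearest target, and all vertices at distance less than $D=\mathrm{dist}(z)$ are finished.

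Some vertices at distance exactly $D$ may be missing. Start with the finished non-targets at distance at most $D$. Repeatedly add any new non-target $u$ that has an arc from a vertex $v$ already included with $\mathrm{dist}(v)+\mathrm{length}(v,u)\le D$. Such a vertex $u$ has distance $D$. This traversal produces $X$, its distances, and a shortest path tree in $O(|X|)$ time.

Every vertex finished before the last step is in $X$. So the phase spends $O(\tau(|X|+1+w/\lg n))$ time exploring. Each of the three nested explorers keeps its values in its own vertex fields. It resets them after a run from a list of the vertices it touched.

**Listing arcs of $\Gamma$.** We must find the cluster and the tree containing a given input vertex. We use two disjoint-set structures with union by size and path compression. For $f\ge n$, a sequence of $f$ finds and $n-1$ unions takes $O(f\alpha(f,n))$ time [17], and $\alpha(f,n)=O(1)$ when $f\ge n\log\log n$. Since $\tau\ge\log\log n$ for large $n$, any $O(m\tau)$ finds take $O(m\tau)$ time.

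**Choosing trees.** Keep the trees not containing $r$ in doubly linked lists, one for each value of $\lfloor\lg w\rfloor$. Weights only grow, so the index of the first non-empty list never decreases. All choices take $O(n)$ time.

**Expanding.** We use the standard method [3, 18]. Record the contractions in a forest whose leaves are the input vertices, with one internal vertex for each phase. Save the parent arcs and exit arcs of each contracted set, and the cluster that each exit arc enters.

To *assign* an arc to a cluster $C$, walk up this forest from the head of the arc to $C$. At each cluster on the way, record the arc and the child from which the walk came. First assign each final cluster other than $\{r\}$ its parent arc. Then process the phases in reverse order. The cluster formed by a phase already knows the child through which it is entered. Assign arcs to its other children as in Lemma 2.1.

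Each cluster is visited by at most one walk, so expansion takes $O(n)$ time. The arcs recorded at the leaves form the answer.

**Proof of Theorem 1.1:** Theorems 2.2 and 3.1 give correctness. By Lemmas 2.3 and 3.2, the explorations take time
$$O\Big(\tau\sum\big(|X|+1+w/\lg n\big)\Big)=O(m\tau),$$
where the sum is over the phases. This also bounds the number of finds. The heaps take $O(m\log\log n)$ time, and the remaining work is linear. $\Box$

## 6 Variants and limits

A *branching* is a set of arcs with no cycle and at most one arc into each vertex. To find a branching of maximum weight, negate the weights and add a new root with an arc of cost zero to every vertex. Theorem 1.1 then gives the following.

**Corollary 6.1.** *A maximum-weight branching can be found deterministically in $O((m+n)\tau)$ time.*

Sections 2, 3, and 5 use the explorer only through its cost and stride. Any explorer of cost $\tau'\ge\log\log n$ and stride $O(1+s/\log n)$ gives an $O(m\tau')$-time arborescence algorithm.

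Further progress is tied to shortest paths, by a well-known reduction. Given non-negative lengths and vertices $x$ and $y$, with every vertex reachable from $x$, add an arc of cost zero from $y$ to every vertex other than $x$ and $y$. Every arborescence rooted at $x$ contains a path to $y$, and any simple path to $y$ extends to an arborescence of the same cost. A faster arborescence algorithm for sparse graphs would therefore also be a faster algorithm for a directed shortest path.

**Remark:** Replace each vertex of high out-degree by a zero-length path. Corollary 4.6 then solves the single-source shortest path problem in $O(m\tau)$ time. For $m=O(n)$ this is slightly below the bound of [9]. The gain comes from using the method inside its own local searches, a natural device for which we claim no priority.

Our algorithm gives no improvement when $m=\Omega(n\log n/\tau)$, and there the algorithm of [13] should be used. We leave open whether minimum arborescences can be found in $O(m)+o(n\log n)$ time at every density, and whether linear time is possible.

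## References

1. M. Blum, R. W. Floyd, V. Pratt, R. L. Rivest, and R. E. Tarjan. Time bounds for selection. *J. Comput. Syst. Sci.* 7, 1973.
2. F. Bock. An algorithm to construct a minimum directed spanning tree in a directed network. In *Developments in Operations Research*, 1971.
3. P. M. Camerini, L. Fratta, and F. Maffioli. A note on finding optimum branchings. *Networks* 9, 1979.
4. B. Chazelle. A minimum spanning tree algorithm with inverse-Ackermann type complexity. *J. ACM* 47, 2000.
5. D. Cheriton and R. E. Tarjan. Finding minimum spanning trees. *SIAM J. Comput.* 5, 1976.
6. Y. J. Chu and T. H. Liu. On the shortest arborescence of a directed graph. *Scientia Sinica* 14, 1965.
7. E. W. Dijkstra. A note on two problems in connexion with graphs. *Numer. Math.* 1, 1959.
8. R. Duan, J. Mao, X. Mao, X. Shu, and L. Yin. Breaking the sorting barrier for directed single-source shortest paths. *STOC*, 2025.
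9. R. Duan, X. Mao, X. Shu, and L. Yin. A faster directed single-source shortest path algorithm. arXiv preprint, 2026.
10. J. Edmonds. Optimum branchings. *J. Res. Nat. Bur. Standards* 71B, 1967.
11. D. Eppstein. Finding the $k$ shortest paths. *SIAM J. Comput.* 28, 1998.
12. M. L. Fredman and R. E. Tarjan. Fibonacci heaps and their uses in improved network optimization algorithms. *J. ACM* 34, 1987.
13. H. N. Gabow, Z. Galil, T. Spencer, and R. E. Tarjan. Efficient algorithms for finding minimum spanning trees in undirected and directed graphs. *Combinatorica* 6, 1986.
14. T. D. Hansen, H. Kaplan, R. E. Tarjan, and U. Zwick. Hollow heaps. *ACM Trans. Algorithms* 13, 2017.
15. D. R. Karger, P. N. Klein, and R. E. Tarjan. A randomized linear-time algorithm to find minimum spanning trees. *J. ACM* 42, 1995.
16. R. Mendelson, R. E. Tarjan, M. Thorup, and U. Zwick. Melding priority queues. *ACM Trans. Algorithms* 2, 2006.
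17. R. E. Tarjan. Efficiency of a good but not linear set union algorithm. *J. ACM* 22, 1975.
18. R. E. Tarjan. Finding optimum branchings. *Networks* 7, 1977.
19. R. E. Tarjan. *Data Structures and Network Algorithms*. SIAM, 1983.
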